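\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\EE{\overline{\mathbb E}}\def\d{{\rm d}}\def\e{{\rm e}}\def\ii{{\rm i}}
\def\D{\mathscr D}\def\F{\mathscr F}\def\B{\mathscr B}\def\A{\mathscr A}\def\I{\mathcal I}

\title{\bf Exact Wasserstein Asymptotics for the Gaussian Approximation of Two-Parameter Empirical Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
Let $S_n$ be the unnormalized empirical process of $n$ independent uniform points in $[0,1]^2$, or the unnormalized sequential empirical process of $n$ independent uniform variables. Let $G_n$ be $\sqrt n$ times the pinned Brownian sheet in the first case, and $\sqrt n$ times the Kiefer process in the second. For every $p\in(1,\infty)$ we prove
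$$\lim_{n\to\infty}\frac1{\log n}\inf\bigg(\E\int_{[0,1]^2}|S_n(x)-G_n(x)|^p\,\d x\bigg)^{1/p}=\frac{(\E|Z|^p)^{1/p}}{\pi\sqrt{24\sqrt3}},$$
where the infimum is over all couplings and $Z$ is standard normal. Under any asymptotically optimal couplings, the error at a uniformly chosen point is asymptotically Gaussian. This Gaussian law is also the smallest possible limit in the convex order.
\end{abstract}

\section{Introduction}

Let $Q=[0,1]^2$, let $U_1,V_1,U_2,V_2,\dots$ be independent and uniform on $[0,1]$, and let $W$ be the Brownian sheet on $Q$. We study two pairs of random functions of $x=(x_1,x_2)\in Q$:
\begin{align*}
&{\rm (E)}\quad S_n(x)=\sum_{\nu\le n}\big(1_{\{U_\nu\le x_1,V_\nu\le x_2\}}-x_1x_2\big),&&G_n(x)=\sqrt n\,\big(W(x)-x_1x_2W(1,1)\big),\\
&{\rm (K)}\quad S_n(x)=\sum_{\nu\le nx_1}\big(1_{\{V_\nu\le x_2\}}-x_2\big),&&G_n(x)=\sqrt n\,\big(W(x)-x_2W(x_1,1)\big).
\end{align*}
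Model (E) is the bivariate empirical process with the pinned sheet. Model (K) is the sequential empirical process with the Kiefer process. A random function on $Q$ is regarded as a random variable under $\P\otimes\d x$, and $\EE$ and $\|\cdot\|_p$ denote the expectation and the $L^p$-norm for this measure. The $p$-Wasserstein distance between the laws of $S_n$ and $G_n$ on $L^p(Q)$ is
$$\W_p(S_n,G_n):=\inf\|S_n-G_n\|_p,$$
with the infimum over all couplings. The problem is to determine its behavior as $n\to\infty$.

For the one-parameter empirical process, Koml\'os, Major and Tusn\'ady \cite{KMT} constructed a coupling with uniform error of the optimal order $\log n$. With two parameters, a uniform error $O(\log^2n)$ was obtained in \cite{KMT} for (K) and by Tusn\'ady \cite{Tus} for (E); detailed proofs are in \cite{CL}. The lower bounds are also stated for the uniform norm. They are the order $\log n$ inherited from an edge of $Q$, and Beck's bound $(\log n)^{(d-1)/2}$ for orthants in dimension $d$ \cite{Beck}. See \cite[Section E.2]{CMU} for a recent account. We know of no published result that determines even the order of $\W_p(S_n,G_n)$.

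Exact Wasserstein constants are known for sums of real variables \cite{Rio,Bob}, and an asymptotic upper bound in fixed dimension is given in \cite{Bonis}. In the random matching problem, exact constants are found by replacing the transport cost with a negative Sobolev norm, an idea proposed in \cite{CLPS} and justified in \cite{AST}. We apply this linearization around a Gaussian measure, once for each of about $\log^2n$ shapes of rectangles, and obtain the following answer.

\begin{thm}\label{T}
Let $\sigma^2=\frac1{24\sqrt3\,\pi^2}$, let $Z$ be standard normal, and let $p\in(1,\infty)$. In both models {\rm (E)} and {\rm (K)}:
\begin{enumerate}
\item[$(1)$] $\displaystyle\lim_{n\to\infty}\frac{\W_p(S_n,G_n)}{\log n}=\sigma\|Z\|_p.$
\item[$(2)$] Take any couplings with $\|S_n-G_n\|_p=O(\log n)$, and let $D$ be a subsequential limit in law of $(S_n-G_n)/\log n$ under $\P\otimes\d x$. Then $\E\varphi(D)\ge\E\varphi(\sigma Z)$ for every convex $\varphi:\R\to\R$.
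\item[$(3)$] For any couplings with $\|S_n-G_n\|_p\sim\W_p(S_n,G_n)$, the law of $(S_n-G_n)/\log n$ under $\P\otimes\d x$ converges to $N(0,\sigma^2)$.
\end{enumerate}
\end{thm}

The upper bound in (1) is proved for $p=1$ as well. We do not prove the lower bound for $p=1$, and we do not determine the rate in the uniform norm. For the latter, the theorem does exclude an inequality of the one-parameter type.

\begin{cor}
In both models:
\begin{enumerate}
\item[$(1)$] The least mean integrated squared error between $n^{-1/2}S_n$ and its Gaussian limit is $(1+o(1))\frac{\log^2n}{24\sqrt3\,\pi^2n}$.
\item[$(2)$] There is no constant $C$ such that, for every $n$, some coupling satisfies
$$\P\Big(\sup_Q|S_n-G_n|>C\log n+t\Big)\le C\e^{-t/C},\quad t\ge0.$$
\end{enumerate}
\end{cor}

Here (1) is the case $p=2$. The inequality in (2) would give $\sigma\|Z\|_p\le C$ for all $p$, which is false.

Section 2 contains a transport inequality for the Gaussian measure, the lattice sum that produces $\sigma$, and a one-parameter estimate. In Section 3 we construct a coupling and prove Proposition \ref{PU}. In Section 4 we test an arbitrary coupling against polynomials and prove Proposition \ref{PL}. Theorem \ref{T} is deduced from these two propositions at the end.

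\section{Some preparations}

Write $L=\log n$ and fix an integer $M\ge2$. For $i,j\ge0$, let $\D_{ij}$ be the set of rectangles $I\times J$, where $I$ and $J$ are $M$-adic intervals of lengths $M^{-i}$ and $M^{-j}$. We call $(i,j)$ the level of these rectangles. Let $R_{ij}(x)$ be the member of $\D_{ij}$ containing $x$. The relative position of $x$ in it is
$$x^{ij}:=(M^ix_1,M^jx_2)\bmod 1 .$$
Constants $C,c>0$, and those implicit in $O(\cdot)$, may depend on $M$, on moment exponents and on other fixed parameters. They never depend on $n$ or on the level. A constant $C_p$ depends on $p$ only.

We use Burkholder's inequality for martingale differences $d_l$ in the form
\begin{equation}\label{BU}
\Big\|\sum_ld_l\Big\|_p^2\le C_p\sum_l\|d_l\|_p^2,\quad p\ge2.
\end{equation}

The first lemma combines an inequality of Ledoux with a pointwise gradient bound for a semigroup. Such gradient bounds are used in the same way in \cite[Section 3]{Wang} to estimate $L^p$-norms of the gradient of an inverse generator.

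\begin{lem}\label{LT}
Let $\gamma$ be the standard Gaussian measure on a Euclidean space, and let $g$ be a bounded probability density with respect to $\gamma$. Then $\W_p(g\gamma,\gamma)\le C_p\|g-1\|_{L^p(\gamma)}$ for $p\ge2$.
\end{lem}

\begin{proof}
Let $P_t$ be the Ornstein--Uhlenbeck semigroup and $\mathcal L$ its generator. By \cite[Theorem 2]{Led},
$$\W_p(g\gamma,\gamma)\le p\,\|\nabla\mathcal L^{-1}(g-1)\|_{L^p(\gamma)}.$$
Mehler's formula and H\"older's inequality give $|\nabla P_tf|\le C_p(\e^{2t}-1)^{-1/2}(P_t|f|^p)^{1/p}$. Take $f=g-1$ and integrate over $t\in(0,\infty)$.
\end{proof}

For an integer $K\ge1$, let $\B=\{(a,b)\in\Z^2:K\le|a|,|b|\le M\}$. For $k=(a,b)$ put $\theta_k=(2\pi)^4a^2b^2$, and define
\begin{equation}\label{V}
v(K,M):=\frac16\sum_{\substack{k,k',k''\in\B\\k+k'+k''=0}}\frac1{\theta_k+\theta_{k'}+\theta_{k''}}.
\end{equation}

\begin{lem}\label{LS}
For fixed $K$, we have $v(K,M)/\log^2M\to2\sigma^2$ as $M\to\infty$.
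\end{lem}

\begin{proof}
The first coordinates of $k,k',k''$ form a point $\mathbf a$ of the planar lattice $\{\mathbf a\in\Z^3:a_1+a_2+a_3=0\}$, whose covolume is $\sqrt3$. The second coordinates form another point $\mathbf b$ of this lattice. In polar coordinates,
$$a_l=\sqrt{2/3}\,|\mathbf a|\cos(\alpha+2\pi l/3),\qquad b_l=\sqrt{2/3}\,|\mathbf b|\cos(\beta+2\pi l/3).$$
The double angle formula gives
$$\sum_{l=1}^3a_l^2b_l^2=\frac16|\mathbf a|^2|\mathbf b|^2\big(2+\cos2(\alpha-\beta)\big).$$
Consider the measure $(\log M)^{-1}\sum|\mathbf a|^{-2}\delta_{\alpha(\mathbf a)}$ on the circle, where the sum is over $K\le|a_l|\le M$. By comparison with an integral, it converges weakly to $3^{-1/2}\d\alpha$. Indeed, the nonzero points with some $|a_l|<K$ lie on finitely many lines and contribute $O(1)$ to the sum, and the hexagon $\max_l|a_l|\le M$ lies between the discs of radii $M$ and $\sqrt3M$. The required limit is therefore
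$$\frac1{3(2\pi)^4}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{\d\alpha\,\d\beta}{2+\cos2(\alpha-\beta)}=\frac1{3\sqrt3\,(2\pi)^2}=2\sigma^2.\qedhere$$
\end{proof}

The edges of $Q$ will be handled by the dyadic scheme of \cite{KMT}.

\begin{lem}\label{LE}
Let $p\ge2$. The process $t\mapsto\sum_{\nu\le n}(1_{\{V_\nu\le t\}}-t)$ can be coupled with $\sqrt n$ times a Brownian bridge so that the difference is $O(\sqrt L)$ in $L^p(\P\otimes\d t)$.
\end{lem}

\begin{proof}
Let $Z_I$ be the normalized Faber--Schauder coefficients of the bridge, indexed by dyadic intervals $I$. Given the number $N_I$ of points in $I$, define the number $N_I'$ in its left half as the binomial quantile transform of $Z_I$. Tusn\'ady's inequality \cite{BM} states that
$$\big|N_I'-\tfrac12N_I-\tfrac12\sqrt{N_I}\,Z_I\big|\le1+Z_I^2/8.$$
The Faber--Schauder coefficients of the difference are $N_I'-\frac12N_I-\frac12\sqrt{n|I|}\,Z_I$. They are martingale differences along nested intervals. Their $L^p$-norms are $O(1)$ for $n|I|\ge1$ by the inequality above, and $O((n|I|)^{1/p})$ for $n|I|<1$. Now apply \eqref{BU}.
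\end{proof}

\section{Upper bound estimate}

The goal of this section is the following half of Theorem \ref{T}(1).

\begin{prp}\label{PU}
In both models, $\limsup_{n\to\infty}\W_p(S_n,G_n)/L\le\sigma\|Z\|_p$ for all $p\in[1,\infty)$.
\end{prp}

As in Tusn\'ady's construction \cite{Tus,CL}, we couple hypergeometric tables of counts one after another. We use $M\times M$ tables with large $M$ in place of $2\times2$ tables, and a quadratic map in place of the quantile transform. Until the final proof, $p\ge2$ is fixed.

We first represent (K) by a point set. Distribute $n$ points as evenly as possible among the $M$ children of $[0,1]$, choosing uniformly the children that receive an extra point. Repeat this independently in every $M$-adic interval. In this section, $U_1<\dots<U_n$ denote the resulting points when the model is (K); they are independent of $(V_\nu)$. Each $M$-adic interval $I$ contains $\lfloor n|I|\rfloor$ or $\lceil n|I|\rceil$ of them, so $\#\{\nu:U_\nu\le t\}=nt+O(L)$. Hence
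$$\tilde S(x):=\sum_{\nu\le n}1_{\{U_\nu\le x_1\}}\big(1_{\{V_\nu\le x_2\}}-x_2\big)$$
differs from $S_n(x)$ by $O(L)$ centered, conditionally independent terms, and
\begin{equation}\label{ST}
\|\tilde S-S_n\|_p=O(\sqrt L).
\end{equation}
In model (E) put $\tilde S=S_n$. In both models, the law of the point set $\{(U_\nu,V_\nu)\}$ is invariant under permuting the children of an $M$-adic interval, in either coordinate.

Let $H\subset\R^{M\times M}$ be the space of matrices with zero row and column sums. Let $\Pi$ be the orthogonal projection onto $H$, and let $\gamma$ be the standard Gaussian measure on $H$. For $y\in H$, let $\I y$ be the function on $Q$ that is bilinear on each square of $\D_{11}$ and has the grid values
$$\I y\Big(\frac rM,\frac sM\Big)=\sum_{r'\le r,\,s'\le s}y_{r's'}.$$
For a function $F$ and $R\in\D_{ij}$, let $F[R]$ be the matrix of rectangular increments of $F$ over the $M^2$ children of $R$. The tensor product of two $M$-adic Faber--Schauder expansions reads
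\begin{equation}\label{FS}
F(x)=x_2F(x_1,1)+x_1F(1,x_2)+\lim_{N\to\infty}\sum_{i,j<N}\big(\I\,\Pi F[R_{ij}(x)]\big)(x^{ij}).
\end{equation}
This holds in $L^p(\P\otimes\d x)$ for $F=\tilde S$ and $F=G_n$. Indeed, the partial sum is the bilinear interpolant, with mesh $M^{-N}$, of $F$ minus the two edge terms.

For $R\in\D_{ij}$, let $T_R$ be the table of point counts in the children of $R$, and set
$$m=m_{ij}=nM^{-i-j-2},\qquad z_R=\frac{T_R-m}{\sqrt m},\qquad w_R=z_R-\Pi z_R .$$
Knowing $w_R$ is equivalent to knowing the margins of $T_R$, that is, its row and column sums. We have $\Pi\tilde S[R]=\Pi T_R$. On the Gaussian side, $\Pi G_n[R]=\sqrt m\,Z_R$, where the $Z_R$ are independent with law $\gamma$. They are also independent of the edge processes $G_n(\cdot,1)$ and $G_n(1,\cdot)$. These are independent Brownian bridges multiplied by $\sqrt n$, except that the first is zero in model (K).

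Every entry of $T_R$ has mean $m$. It is binomial in model (E). In model (K) it is binomial given $(U_\nu)$, with conditional mean within $1$ of $m$. Bernstein's inequality and the moments of the binomial law give, for every finite $p_0\geq1$,
\begin{equation}\label{MO}
\begin{split}
&\|z_R\|_{p_0}\le C,\qquad\P\big(|z_R|>\tfrac12\log m\big)\le C\e^{-c\log^2m}\qquad(m\ge1),\\
&\|T_R\|_p\le Cm^{1/p}\qquad(m\le1).
\end{split}
\end{equation}
We say that $(i',j')$ precedes $(i,j)$ if $j'<j$, or if $j'=j$ and $i'<i$.

\begin{lem}\label{LH}
Condition on the unordered sets $\{U_\nu\}$ and $\{V_\nu\}$, and on all tables whose level precedes $(i,j)$. Then the tables $T_R$, $R\in\D_{ij}$, are independent and have known margins. Among the tables $t$ with these margins, the probability of $T_R=t$ is proportional to $1/\prod_{r,s}t_{rs}!$.
\end{lem}

\begin{proof}
The margins are counts in rectangles of levels $(i+1,j)$ and $(i,j+1)$. The former are given by the tables of level $(i,j-1)$, or by $\{U_\nu\}$ if $j=0$. The latter are given by the tables of level $(i-1,j)$, or by $\{V_\nu\}$ if $i=0$.

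Condition on every $U_\nu$, on the first $j$ digits of every $V_\nu$, and on the set $\{V_\nu\}$. In each horizontal strip of height $M^{-j}$, the next digits of the points form a uniform arrangement of a known multiset, independently over strips. Condition further on how often each digit occurs in each $R\in\D_{ij}$. The arrangements inside the different $R$ are then independent and uniform, and counting them gives the stated law. This conditioning determines all the data in the lemma, and the resulting law depends only on the margins.
\end{proof}

The first correction to the Gaussian approximation of this law is the cubic
$$h(z)=\frac16\sum_{r,s}(z_{rs}^3-3z_{rs}).$$
The next lemma solves the corresponding linearized transport equation.

\begin{lem}\label{LQ}
There is a quadratic polynomial map $q:\R^{M\times M}\to H$ with the following properties.
\begin{enumerate}
\item[$(1)$] For $y\in H$ and $w\in H^\perp$, the expression $h(y+w)-y\cdot q(y+w)+{\rm div}_y\,q(y+w)$ does not depend on $y$.
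\item[$(2)$] Let $g$ be a standard Gaussian matrix and $v_M:=\|\I q(g)\|_2^2$. Then $\limsup_{M\to\infty}v_M/\log^2M\le2\sigma^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the orthonormal basis of $\R^M$ given by $e_0=M^{-1/2}$ and
$$e_a(r)=\sqrt{2/M}\cos\frac{\pi a(r-1/2)}M,\quad 1\le a<M.$$
For $k=(a,b)\in\{0,\dots,M-1\}^2$, let $e_k=e_a\otimes e_b$, $z_k=z\cdot e_k$, and
$$\vartheta_k=16M^2\sin^2\frac{\pi a}{2M}\sin^2\frac{\pi b}{2M}.$$
The $e_k$ with $\vartheta_k>0$ span $H$. The partial sums of $e_a$ equal $\sqrt{2/M}\sin\frac{\pi ar}M\big/(2\sin\frac{\pi a}{2M})$, and these vectors are orthogonal. Jensen's inequality on each grid square therefore gives
\begin{equation}\label{IY}
\int_Q|\I y|^2\d x\le\sum_{\vartheta_k>0}\frac{y_k^2}{\vartheta_k},\quad y\in H.
\end{equation}

Let $\kappa_{kk'k''}=\sum_{r,s}(e_ke_{k'}e_{k''})(r,s)$ and $\Theta=\vartheta_k+\vartheta_{k'}+\vartheta_{k''}$. In terms of Wick products, $h=\frac16\sum\kappa_{kk'k''}\,{:}z_kz_{k'}z_{k''}{:}$. Define
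$$q_k(z)=\frac12\sum_{k',k''}\kappa_{kk'k''}\frac{\vartheta_k}\Theta\,{:}z_{k'}z_{k''}{:}\qquad(\vartheta_k>0).$$
We have $(z_k-\partial_k)\,{:}z_{k'}z_{k''}{:}={:}z_kz_{k'}z_{k''}{:}$. After symmetrizing in the three indices, $\sum_k(z_k-\partial_k)q_k$ becomes the part of $h$ with $\Theta>0$. The part with $\Theta=0$ depends only on $w$. This proves (1).

By \eqref{IY} and the same symmetrization,
$$v_M\le\frac12\sum_{\Theta>0}\frac{\kappa_{kk'k''}^2\vartheta_k}{\Theta^2}=\frac16\sum_{\Theta>0}\frac{\kappa_{kk'k''}^2}\Theta.$$
The coefficient factorizes as $\kappa_{kk'k''}=\kappa_{aa'a''}\kappa_{bb'b''}$, with the following one-dimensional factors.
\begin{itemize}
\item If $a,a',a''\ge1$, then $\kappa_{aa'a''}^2=1/(2M)$ when one index is the sum of the other two or when $a+a'+a''=2M$. Otherwise it is zero.
\item If one index is zero, then $\kappa_{aa'a''}^2=1/M$ when the other two are equal. Otherwise it is zero.
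\end{itemize}
Let $A$ and $B$ be the largest entries of the two triples. In a nonzero term, each triple has two entries that are at least half its maximum. So one of $k,k',k''$ has $a\ge A/2$ and $b\ge B/2$, whence $\Theta\ge A^2B^2/M^2$ and $\kappa^2/\Theta\le(AB)^{-2}$.

The number of contributing triples with maximum $A$ is at most a universal constant times $A$, and three of them contain a zero. For fixed small $\delta>0$, the terms with a zero index or with $\max(A,B)>\delta M$ therefore sum to at most $C(\delta)\log M$. Every other term is at most
$$\big(1+O(\delta^2)\big)\frac4{\theta_k+\theta_{k'}+\theta_{k''}},$$
uniformly in $M$. By choosing signs, it corresponds to exactly four terms of \eqref{V} with $K=1$. Thus $v_M\le(1+O(\delta^2))v(1,M)+C(\delta)\log M$, and Lemma \ref{LS} gives (2).
\end{proof}

\begin{lem}\label{LC}
There is $m_0=m_0(M,p)$ such that the following holds. From $T=T_R$ and independent auxiliary randomness one can construct $Z_R$, with law $\gamma$ and independent of $w=w_R$, for which $E_R:=\Pi T-\sqrt m\,Z_R$ satisfies
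\begin{align}
\|E_R\|_p&\le C\min(1,m^{1/p}),\label{C1}\\
\Big\|\sup_Q\big|\I\big(E_R-q(Z_R+w)\big)\big|\Big\|_p&\le1\quad\text{if }m\ge m_0.\label{C2}
\end{align}
\end{lem}

\begin{proof}
For $m<m_0$, take $Z_R$ independent of $T$ and use \eqref{MO}. Now let $m$ be large, write $z=z_R$, and put $\delta=m^{-1}\log^4m$.

(a) Smoothing. The grid values of $\I y$ identify $H\cap\Z^{M\times M}$ with $\Z^{(M-1)^2}$. Hence the symmetric set $P=\{u\in H:\sup_Q|\I u|\le\frac12\}$ is a fundamental domain of this lattice, up to a null set. Given $T$, draw $u\in P$ with density proportional to $\exp(-|\Pi T+u|^2/2m)$, and let $\zeta=(\Pi T+u)/\sqrt m$.

Given $w$, the density of $\zeta$ with respect to $\gamma$ is constant on each cell $\Pi z+m^{-1/2}P$. It equals the conditional probability of the table divided by the $\gamma$-measure of the cell. For $|z|\le3\log m$, Stirling's formula shows that this probability is a function of $(m,w)$ times
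$$\exp\big(-\tfrac12|\Pi z|^2+m^{-1/2}h(z)+O(\delta)\big).$$
By the symmetry of $P$, the measure of the cell is a function of $m$ times $\exp(-\frac12|\Pi z|^2+O(\delta))$. On these cells the density of $\zeta$ is thus
\begin{equation}\label{DE}
c(m,w)\exp\big(m^{-1/2}h(z)+O(\delta)\big).
\end{equation}

(b) Removing the cubic term. Fix a smooth $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $|w|\le\log m$, define
$$\Psi(y)=y+m^{-1/2}\chi(|y|/\log m)\,q(y+w),\quad y\in H.$$
Both $\Psi-{\rm id}$ and its derivative are $O(\sqrt\delta)$, so $\Psi$ is a diffeomorphism. Let $y=\Psi^{-1}(\zeta)$ and $\Omega_0=\{|w|\le\log m,\ |y|\le\log m\}$. Since $|y+w-z|=O(\sqrt\delta)$, \eqref{MO} gives $\P(\Omega_0^c)\le C\e^{-c\log^2m}$.

By \eqref{DE} and the change of variables formula, the conditional density of $y$ with respect to $\gamma$ on the ball $\{|y|\le\log m\}$ is
$$c(m,w)\exp\Big(m^{-1/2}\big\{h(y+w)-y\cdot q(y+w)+{\rm div}_y\,q(y+w)\big\}+O(\delta)\Big).$$
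By Lemma \ref{LQ}(1), the term in braces does not depend on $y$. So, given $w$ and $\Omega_0$, the density of $y$ is within $O(\delta)$ of $1$ in $L^{2p}(\gamma)$.

(c) Coupling. On $\Omega_0$, use Lemma \ref{LT} to couple $y$ with $Z_R\sim\gamma$, conditionally on $w$, at $L^{2p}$-distance $O(\delta)$. On $\Omega_0^c$, draw $Z_R$ independently. Then $Z_R$ has law $\gamma$ given $w$. On $\Omega_0$ we have
$$E_R-q(Z_R+w)+u=\sqrt m\,(y-Z_R)+q(y+w)-q(Z_R+w),$$
which is $O(\sqrt m\,\delta)=o(1)$ in $L^p$. On $\Omega_0^c$ the left side is $o(1)$ in $L^p$ by H\"older's inequality and \eqref{MO}. Since $|\I u|\le\frac12$, this proves \eqref{C2} for large $m_0$, and \eqref{C1} follows.
\end{proof}

We can now define the coupling. Draw each nonzero edge process of $G_n$ from its conditional law given the corresponding edge process of $\tilde S$, according to Lemma \ref{LE}. Draw each $Z_R$ from $T_R$ according to Lemma \ref{LC}. All auxiliary variables are independent.

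Let $\F_{ij}$ be generated by the point $x$, the data in Lemma \ref{LH}, the Gaussian edge processes, and the $Z_R$ of preceding levels. By Lemmas \ref{LH} and \ref{LC}, given $\F_{ij}$, the $Z_R$ with $R\in\D_{ij}$ are independent with law $\gamma$. The two Gaussian edges are independent because $\{U_\nu\}$ and $\{V_\nu\}$ are. Hence \eqref{FS} defines a process $G_n$ with the correct law.

The term of level $(i,j)$ in the expansion of $\tilde S-G_n$, and its conditional mean, are
$$X_{ij}:=(\I E_{R_{ij}(x)})(x^{ij}),\qquad\beta_{ij}:=\EE[X_{ij}\mid\F_{ij}].$$

\begin{lem}\label{LB}
Uniformly in $N$, we have $\big\|\sum_{i,j<N}\beta_{ij}\big\|_p\le C_pL/\log M+O(\sqrt L)$.
\end{lem}

\begin{proof}
Let $N_R$ be the number of points in $R=R_{ij}(x)$. Let $\mathbf r$ and $\mathbf c$ be the vectors of row and column sums of $T_R$, with $N_R/M$ subtracted from every entry. The mean of a hypergeometric table gives
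$$\beta_{ij}=N_R^{-1}\,\I(\mathbf r\otimes\mathbf c)(x^{ij}),$$
with the value $0$ if $N_R=0$.

Condition on $x$ and on the counts in all rectangles of levels $(i',j)$, $i'\ge0$. Then $\mathbf r$ and $N_R$ are known, while $\mathbf c$ has mean zero by the permutation invariance. So the sums $\sum_{i<N}\beta_{ij}$ are martingale differences in $j$. Exchanging the coordinates shows that the $\beta_{ij}$ are martingale differences in $i$ for fixed $j$. Two applications of \eqref{BU} give
$$\Big\|\sum_{i,j<N}\beta_{ij}\Big\|_p^2\le C_p\sum_{i,j}\|\beta_{ij}\|_p^2.$$

Suppose $m\ge1$, so that $n|R|\ge M^2$. The count in a union of rows, or of columns, of $R$ is binomial. In model (K) this holds given $(U_\nu)$, and the conditional mean is within $M$ of the unconditional one. Hence all partial sums of $\mathbf r$ and $\mathbf c$ have $L^{2p}$-norm at most $C_p\sqrt{n|R|}$. Moreover $|\beta_{ij}|\le N_R$, and $\P(N_R<n|R|/2)\le\e^{-c_0n|R|}$ with a universal $c_0>0$. It follows that $\|\beta_{ij}\|_p\le C_p$. There are at most $(L/\log M)^2$ such levels.

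For $m<1$, \eqref{MO} gives $\|\beta_{ij}\|_p^2\le Cm^{2/p}$, and these terms sum to $O(L)$.
\end{proof}

Call a level good if $\min(i,j,\log m_{ij})\ge\sqrt L$. The number of good levels is $(1+o(1))L^2/(2\log^2M)$, and
\begin{equation}\label{BAD}
\sum_{(i,j)\text{ not good}}\min(1,m_{ij}^{2/p})=O(L^{3/2}).
\end{equation}
Let $\bar q(y,w)=q(y+w)-\int q(y'+w)\gamma(\d y')$. For a good level and $R=R_{ij}(x)$, put
$$D_{ij}:=\big(\I\bar q(Z_R,w_R)\big)(x^{ij}).$$
For all other levels put $D_{ij}=0$.

\begin{lem}\label{LG}
Under $\P\otimes\d x$, the sum $L^{-1}\sum_{i,j}D_{ij}$ converges in law, and with all absolute moments, to a centered normal variable of variance at most $v_M/(2\log^2M)$.
\end{lem}

\begin{proof}
The $D_{ij}$ are martingale differences with bounded moments of every order. Their conditional variances are $\Gamma(w_R,x^{ij})$, where
$$\Gamma(w,x)=\int|\I\bar q(y,w)(x)|^2\gamma(\d y)$$
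is continuous and of polynomial growth.

Take good levels $(i,j)$ and $(i',j')$, depending on $n$, with $|i-i'|\to\infty$ and $|j-j'|\to\infty$. Let $R,R'$ be their rectangles containing $x$. Fix $x$, and in model (K) also fix $(U_\nu)$. Then $(z_R,z_{R'})$ is a sum of independent, uniformly small vectors, and its mean tends to zero. The covariance matrices of $z_R$ and $z_{R'}$ tend to the identity. The cross covariances are
$$O\big(|R\cap R'|/\sqrt{|R||R'|}\big)=O\big(M^{-(|i-i'|+|j-j'|)/2}\big).$$
So $(z_R,z_{R'})$ converges to a pair of independent standard Gaussian matrices, uniformly in the fixed data. Also $x^{ij}$ and $x^{i'j'}$ are uniform on $Q$ and asymptotically independent.

By \eqref{MO}, the first and second moments of the conditional variances converge accordingly. Hence their average over the good levels converges in $L^2$ to $\EE\,\Gamma(g-\Pi g,x)$, with $g$ a standard Gaussian matrix. This constant is at most $v_M$, since conditional centering does not increase the $L^2$-norm. The martingale central limit theorem \cite[Section 3.2]{HH} gives convergence in law, and \eqref{BU} bounds all moments.
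\end{proof}

It remains to collect the estimates.

\begin{proof}[Proof of Proposition \ref{PU}]
Let $p\ge2$. The variables $X_{ij}-\beta_{ij}-D_{ij}$ are martingale differences. At a good level, such a variable is the conditionally centered version of $\I(E_R-q(Z_R+w_R))(x^{ij})$. By \eqref{C2}, its $L^p$-norm is at most $2$ for large $n$. At the other levels we use \eqref{C1} and \eqref{BAD}. Combining \eqref{BU}, \eqref{ST}, \eqref{FS} and Lemmas \ref{LE} and \ref{LB}, we get
\begin{equation}\label{RE}
\Big\|S_n-G_n-\sum_{i,j}D_{ij}\Big\|_p\le\frac{C_pL}{\log M}+O(L^{3/4}).
\end{equation}
For $p<2$, \eqref{RE} holds with the coupling built for $p=2$. In either case Lemma \ref{LG} yields
$$\limsup_{n\to\infty}\frac{\W_p(S_n,G_n)}L\le\Big(\frac{v_M}{2\log^2M}\Big)^{1/2}\|Z\|_p+\frac{C_p}{\log M}.$$
Let $M\to\infty$ and apply Lemma \ref{LQ}(2).
\end{proof}

\section{Lower bound estimate}

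We now show that no coupling does better.

\begin{prp}\label{PL}
Let $p>1$. In either model, take couplings for which $\Delta:=S_n-G_n$ satisfies $\|\Delta\|_p=O(L)$. If $D$ is a subsequential limit in law of $\Delta/L$, then $\E\varphi(D)\ge\E\varphi(\sigma Z)$ for every convex $\varphi$.
\end{prp}

We construct a quadratic functional of the Gaussian noise whose joint moments with $\Delta$, to first order in $\Delta$, are asymptotically the same for all such couplings. In this section $U_\nu=\nu/n$ in model (K).

Fix integers $r\ge1$, $K>4r$ and $M\ge2K$. Let $\B$, $\theta_k$ and $v=v(K,M)>0$ be as in \eqref{V}. The window
$$\omega(t)=(1-\cos^{2r}\pi t)^2$$
is a trigonometric polynomial of degree $2r$ with values in $[0,1]$. It vanishes to fourth order at $0$ and $1$. For an $M$-adic interval $I$, let $u_{I,a}$ be the function $\omega(t)\e^{2\pi\ii at}$, carried affinely from $[0,1]$ to $I$ and extended by zero. For $R=I\times J$ and $k=(a,b)\in\B$, put
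$$f_{R,k}=u_{I,a}\otimes u_{J,b},\qquad\psi_{R,k}=|R|\,\partial_1\partial_2f_{R,k},\qquad n_R=n|R|.$$
Both factors of $f=f_{R,k}$ have integral zero. Integration by parts therefore gives, in both models,
$$S(f):=\int_QS_n\,\partial_1\partial_2f\,\d x=\sum_{\nu\le n}f(U_\nu,V_\nu),\qquad G(f):=\int_QG_n\,\partial_1\partial_2f\,\d x=\sqrt n\int_Qf\,\d W.$$
Define the complex vectors $s_R=n_R^{-1/2}(S(f_{R,k}))_{k\in\B}$ and $g_R=n_R^{-1/2}(G(f_{R,k}))_{k\in\B}$. Then
\begin{equation}\label{SG}
\sqrt{n_R}\,(s_{R,k}-g_{R,k})=\frac1{|R|}\int_R\Delta\,\psi_{R,k}\,\d x.
\end{equation}
The functions $\psi_{R,k}$ are uniformly bounded, so Jensen's inequality gives
\begin{equation}\label{CLOSE}
\|s_R-g_R\|_p\le CL\,n_R^{-1/2}\qquad\text{for }R=R_{ij}(x).
\end{equation}

Our test polynomial and its gradient field are
$$\Phi(s)=\frac16\sum_{\substack{k,k',k''\in\B\\k+k'+k''=0}}\frac{s_ks_{k'}s_{k''}}{\theta_k+\theta_{k'}+\theta_{k''}},\qquad\xi_{ij}(x)=\sum_{k\in\B}\partial_k\Phi(g_R)\,\psi_{R,k}(x),\quad R=R_{ij}(x).$$
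The field $\xi_{ij}$ is real, by the symmetry $k\mapsto-k$. Since $\omega^2$ has degree $4r<K$, we have $\E[g_{R,k'}g_{R,k''}]=0$ whenever $k'+k''\in\B$. So $\partial_k\Phi(g_R)$ and $\xi_{ij}(x)$ are centered Gaussian quadratic forms. Below, $C_\omega$ depends on $\omega$ only.

\begin{lem}\label{LV}
For every finite set $\Lambda$ of levels,
$$\Big\|\sum_{(i,j)\in\Lambda}\xi_{ij}\Big\|_2^2\le(1+C_\omega/K)^2\,v\,|\Lambda|.$$
\end{lem}

\begin{proof}
Let $\phi_{I,a}=|I|^{1/2}u_{I,a}'/(2\pi\ii a)$ for $K\le|a|\le M$. Let $F_i$ be a linear combination of those $\phi_{I,a}$ with $|I|=M^{-i}$, and let $c_i$ be the $\ell^2$-norm of its coefficients. The primitive $\tilde F_i(t)=\int_0^tF_i$ vanishes at $0$ and $1$. Parseval's identity on each $I$ gives, in $L^2[0,1]$,
$$\|F_i\|\le(1+C_\omega/K)c_i,\qquad\|F_i'\|\le C_\omega M^{i+1}c_i,\qquad\|\tilde F_i\|\le M^{-i}c_i/K.$$
For $i<i'$, integration by parts gives $|\langle F_i,F_{i'}\rangle|\le C_\omega K^{-1}M^{i+1-i'}c_ic_{i'}$. Hence the Gram matrix of all the $\phi_{I,a}$ has norm at most $1+C_\omega/K$, after enlarging $C_\omega$. Taking tensor products,
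$$\int_Q\Big|\sum_{R,k}c_{R,k}\psi_{R,k}\Big|^2\d x\le(1+C_\omega/K)^2\sum_{R,k}|R|\,\theta_k|c_{R,k}|^2.$$
Since $0\le\omega\le1$, the Hermitian covariance matrix of $g_R$ is at most the identity. Wick's formula and symmetrization then give
$$\sum_k\theta_k\,\E|\partial_k\Phi(g_R)|^2\le\frac12\sum_{k+k'+k''=0}\frac{\theta_k}{(\theta_k+\theta_{k'}+\theta_{k''})^2}=v.$$
The last two inequalities prove the lemma.
\end{proof}

Next we group the levels into blocks. Fix an integer $N\ge2$ and put
$$\ell=\Big\lfloor\frac L{N\log M}\Big\rfloor,\qquad\ell'=\ell-\lceil\sqrt L\rceil,\qquad\A=\{\alpha\in\Z_{\ge0}^2:\alpha_1+\alpha_2\le N-2\}.$$
Thus $|\A|=N(N-1)/2$. For $\alpha\in\A$, define
$$\Lambda_\alpha=\ell\alpha+\{0,\dots,\ell'-1\}^2,\qquad Y_\alpha=\frac1L\sum_{(i,j)\in\Lambda_\alpha}\xi_{ij}.$$

\begin{lem}\label{LY}
There is $\rho\in[0,(1+C_\omega/K)^2v]$, independent of $N$, with the following property. Under $\P\otimes\d x$, the vector $(Y_\alpha)_{\alpha\in\A}$ converges in law and with all moments to a vector of independent $N(0,\rho/(N\log M)^2)$ variables.
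\end{lem}

\begin{proof}
Fix $x$. The covariances between entries of $g_{R_{ij}(x)}$ and $g_{R_{i'j'}(x)}$ are bounded by $M^{-(|i-i'|+|j-j'|)/2}$. By Wick's formula and the scaling of white noise,
$$\E[\xi_{ij}(x)\xi_{i'j'}(x)]=c_{i-i',j-j'}(x^{i\wedge i',\,j\wedge j'})$$
for functions satisfying $|c_{a,b}|\le CM^{-|a|-|b|}$. Put $\rho=\sum_{a,b}\int_Qc_{a,b}\,\d x$. Apply the mean ergodic theorem to the commuting maps $x_1\mapsto Mx_1$ and $x_2\mapsto Mx_2$ modulo $1$. It shows that the uniformly bounded functions $\E[Y_\alpha(x)Y_{\alpha'}(x)]$ converge in $L^2(\d x)$ to $1_{\{\alpha=\alpha'\}}\rho/(N\log M)^2$.

By Schur's test, the covariance matrix of the whole family $(g_{R_{ij}(x)})_{i,j}$ has bounded norm. A fixed linear combination of the $Y_\alpha(x)$ is therefore a centered quadratic form in white noise, with operator norm $O(1/L)$ and bounded variance. Its cumulants of order at least three are $O(1/L)$, uniformly in $x$. This proves the convergence. The bound on $\rho$ follows from Lemma \ref{LV}.
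\end{proof}

Call a tuple of elements of $\A$ separated if their first coordinates are distinct and their second coordinates are distinct. Put $\tau=v\,(\int_0^1\omega^3\,\d t)^2>0$.

\begin{lem}\label{LK}
For every separated tuple $(\alpha^1,\dots,\alpha^d)$ with $d\ge1$,
$$\lim_{n\to\infty}\EE\Big[\frac\Delta L\prod_{l=1}^dY_{\alpha^l}\Big]=\frac\tau{(N\log M)^2}\,1_{\{d=1\}}.$$
\end{lem}

\begin{proof}
Let $\varepsilon=M^{-\sqrt L/2}$. Call a quantity negligible if it is $O(L^C\varepsilon^c)$; it is then smaller than every power of $1/L$. Choose levels $(i_l,j_l)\in\Lambda_{\alpha^l}$, and write $\xi_l=\xi_{i_lj_l}$ and $R_l=R_{i_lj_l}(x)$. Then $n_{R_l}\ge\varepsilon^{-2}$. The $i_l$ differ pairwise by at least $\sqrt L$, and so do the $j_l$. Since $|\Lambda_\alpha|/L^2\to(N\log M)^{-2}$, it suffices to prove, uniformly in the chosen levels, that
\begin{equation}\label{KEY}
\EE[\Delta\,\xi_1\cdots\xi_d]-\tau1_{\{d=1\}}\quad\text{is negligible.}
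\end{equation}

(a) Cumulants. Let $f_1,\dots,f_t$ be functions of the form $f_{R,k}$ whose rectangles have width at least $1/n$. Each $f_l(U_\nu,V_\nu)$ is centered, and cumulants add over $\nu$. Hence
\begin{equation}\label{CU}
\begin{split}
&{\rm cum}\big(S(f_1),\dots,S(f_t)\big)=n\int_Qf_1\cdots f_t\,\d x+O(1),\qquad t=2,3,\\
&\big|{\rm cum}\big(S(f_1),\dots,S(f_t)\big)\big|\le C\min n_R,\qquad t\ge2,
\end{split}
\end{equation}
where the minimum is over the rectangles involved. In the first line, the error is zero in model (E). In model (K) it is the error of a Riemann sum for a function of bounded variation. The second line follows from $|f_l|\le1$ and $\sum_\nu\P((U_\nu,V_\nu)\in R)\le2n_R$.

Consequently all moments of the vectors $s_{R_l}$ are bounded. Moreover, a joint cumulant of at least three of their entries is $O((\max n_R)^{-1/2})$, where the maximum is over the rectangles involved. Below we write $s=(s_{R_l})_{l\le d}$ and $g=(g_{R_l})_{l\le d}$, and we put $n_0=\min_ln_{R_l}$.

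(b) Suppose that one level has both the largest $i_l$ and the largest $j_l$. Let it be the level $l=1$, and put $R=R_1$. Then $n_R=n_0$, and $n_{R_l}\ge\varepsilon^{-2}n_0$ for $l\ge2$.

Let $A(g)$ be the value of $\xi_2\cdots\xi_d$ at the center of $R$, with $A=1$ if $d=1$. This is a polynomial in $g_{R_2},\dots,g_{R_d}$ with bounded coefficients. For $l\ge2$, each side of $R$ is at most $\varepsilon^2$ times the corresponding side of $R_l$. Replacing $\xi_2\cdots\xi_d$ by $A(g)$ thus changes the product $\xi_1\cdots\xi_d$ by $O(\varepsilon^2(1+|g|)^{2d})$. By H\"older's inequality and \eqref{SG}, the expectation in \eqref{KEY} equals
$$\sqrt{n_0}\;\EE\big[A(g)\,\nabla\Phi(g_R)\cdot(s_R-g_R)\big]$$
up to a negligible term.

Fix $p_1\in(1,p\wedge2)$. Taylor's formula gives
$$|\Phi(s_R)-\Phi(g_R)-\nabla\Phi(g_R)\cdot(s_R-g_R)|\le C|s_R-g_R|^{p_1}(1+|s|+|g|)^3.$$
By \eqref{CLOSE} and H\"older's inequality, this remainder contributes $O(L^{p_1}n_0^{(1-p_1)/2})$, which is negligible. Applying \eqref{CLOSE} at the levels $l\ge2$ gives
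$$\sqrt{n_0}\;\EE\big|(A(s)-A(g))\Phi(s_R)\big|=O(L\varepsilon).$$
We are left with
\begin{equation}\label{MA}
\sqrt{n_0}\,\Big(\EE[A(s)\Phi(s_R)]-\EE[A(g)\Phi(g_R)]\Big),
\end{equation}
which does not depend on the coupling.

Fix $x$ and expand both expectations in cumulants. By \eqref{CU}, the covariances of $s$ and $g$ differ by $O(1/n_0)$. A cumulant of order at least three that involves some $s_{R_l}$ with $l\ge2$ is $O(\varepsilon n_0^{-1/2})$. The only other cumulant of order at least three is that of the three variables in a monomial of $\Phi$. It equals
$$n_0^{-1/2}\Big\{\Big(\int_0^1\omega^3\,\d t\Big)^2+O(1/n_0)\Big\}.$$
Hence \eqref{MA} equals $\tau\,\EE A(g)+O(\varepsilon)$.

If $d=1$, this is \eqref{KEY}. If $d\ge2$, then $A(g)$ is a product of centered quadratic forms of different levels. Every nonzero Wick pairing in it contains a covariance between different levels, and such a covariance is $O(\varepsilon)$. So $\EE A(g)=O(\varepsilon)$, and \eqref{KEY} holds again.

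(c) Otherwise, we may assume that $i_1$ is the largest $i_l$ and $j_2$ is the largest $j_l$. Put $R=R_{i_1j_2}(x)$. This rectangle lies in every $R_l$ and satisfies $n_R\le\varepsilon^2n_0$. Its width is that of $R_1$, so it is at least $1/n$.

Each $\psi_{R_l,k}$ is a product of a function of $x_1$ and a function of $x_2$. On $R$, all these factors are constant up to $O(\varepsilon^2)$, except the $x_1$-factor for $l=1$ and the $x_2$-factor for $l=2$. Freezing the others at the center of $R$ gives
$$\xi_1\cdots\xi_d=\sum_{k\in\B}A_k(g)\,\psi_{R,k}+O\big(\varepsilon^2(1+|g|)^{2d}\big)\quad\text{on }R,$$
where the $A_k$ are polynomials with bounded coefficients. By \eqref{SG}, we must show that $\EE[A_k(g)(S(f)-G(f))]$ is negligible for $f=f_{R,k}$.

By \eqref{CU}, every moment norm of $S(f)$ is $O(1+\sqrt{n_R})=O(\varepsilon\sqrt{n_0})$. Together with \eqref{CLOSE}, this gives
$$\EE\big|(A_k(s)-A_k(g))S(f)\big|=O(L\varepsilon).$$
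It remains to compare $\E[A_k(s)S(f)]$ with $\E[A_k(g)G(f)]$ for fixed $x$. In the cumulant expansion, consider the block containing $S(f)$.
\begin{itemize}
\item If it has at least three elements, its cumulant is $O(n_R/n_0)=O(\varepsilon^2)$, and the other factors are bounded.
\item If it has two elements, its cumulant is $O(n_R/\sqrt{n_0})=O(\varepsilon^2\sqrt{n_0})$, and it differs from the Gaussian one by $O(n_0^{-1/2})$. The moment of the remaining variables is bounded, and it differs from the Gaussian one by $O(n_0^{-1/2})$.
\end{itemize}
The total difference is $O(\varepsilon)$, which proves \eqref{KEY}.
\end{proof}

These moment identities determine a conditional expectation of the limiting error.

\begin{proof}[Proof of Proposition \ref{PL}]
By Fatou's lemma $D\in L^p$. Since $\EE\Delta=0$ and $p>1$, we have $\E D=0$. Pass to a further subsequence along which $\Delta/L$ and $(Y_\alpha)$ converge jointly in law. The products in Lemma \ref{LK} are uniformly integrable, so the identities there hold for the limit. The case $d=1$ shows that $\rho>0$.

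After normalization, we obtain independent standard normal variables $(Z_\alpha)_{\alpha\in\A}$, coupled with $D$, such that for separated tuples
$$\E[D\,Z_{\alpha^1}\cdots Z_{\alpha^d}]=\frac\tau{\sqrt\rho\,N\log M}\,1_{\{d=1\}}.$$
The variable $Z^{(N)}=|\A|^{-1/2}\sum_\alpha Z_\alpha$ is standard normal, and
$$\lim_{N\to\infty}\E[DZ^{(N)}]=\lambda:=\frac\tau{\sqrt{2\rho}\,\log M}.$$

For $d\ge2$, the Hermite polynomial $H_d$ satisfies
$$H_d(Z^{(N)})=|\A|^{-d/2}\sum_{\alpha^1,\dots,\alpha^d\in\A}{:}Z_{\alpha^1}\cdots Z_{\alpha^d}{:}\,.$$
For a separated tuple, the Wick product is the ordinary product, so its product with $D$ has mean zero. The other tuples form a fraction $O(1/N)$ of all tuples. Their contribution is therefore $O(N^{-1/2})$ in $L^2$, and by hypercontractivity also in $L^{p/(p-1)}$. Thus $\E[D\,H_d(Z^{(N)})]\to0$ as $N\to\infty$.

The marginal laws of $(D,Z^{(N)})$ do not depend on $N$. A subsequential limit gives a pair $(D,Z)$ with
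$$\E[(D-\lambda Z)H_d(Z)]=0,\quad d\ge0.$$
Polynomials are dense in $L^{p/(p-1)}$ of the Gaussian measure, so $\E[D\mid Z]=\lambda Z$. Jensen's inequality gives $\E\varphi(D)\ge\E\varphi(\lambda Z)$.

By Lemma \ref{LY},
$$\lambda\ge\frac{(\int_0^1\omega^3\,\d t)^2}{1+C_\omega/K}\Big(\frac{v(K,M)}{2\log^2M}\Big)^{1/2}.$$
Let $M\to\infty$, then $K\to\infty$, then $r\to\infty$. By Lemma \ref{LS}, the right side tends to $\sigma$. If $\varphi$ is convex and Lipschitz, then $\E\varphi(\lambda Z)$ is continuous and nondecreasing in $\lambda\ge0$, so $\E\varphi(D)\ge\E\varphi(\sigma Z)$. A general convex $\varphi$ is an increasing limit of convex Lipschitz functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
Assertion (2) is Proposition \ref{PL}. Take any couplings with $\|\Delta\|_p\sim\W_p(S_n,G_n)$. By Proposition \ref{PU}, the variables $\Delta/L$ are bounded in $L^p$. Along any subsequence on which they converge in law to some $D$, Proposition \ref{PL}, Fatou's lemma and Proposition \ref{PU} give
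$$\sigma\|Z\|_p\le\|D\|_p\le\liminf\frac{\|\Delta\|_p}L\le\limsup\frac{\|\Delta\|_p}L\le\sigma\|Z\|_p.$$
This proves (1). Since $\E D=0$, it also gives
$$0=\E|D|^p-\E|\sigma Z|^p=p(p-1)\int_\R|t|^{p-2}\big\{\E(D-t)^+-\E(\sigma Z-t)^+\big\}\,\d t.$$
The function in braces is continuous, and it is nonnegative by (2). Hence it vanishes identically, and $D$ has the law of $\sigma Z$. This proves (3).
\end{proof}

\end{document}
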